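\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainproblem}{Main Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Area-contracting cascades of zero entropy]{Every area-contracting cascade of zero entropy is eventually a cascade of period doublings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morse--Smale diffeomorphisms of surfaces realize every finite set of algebraic periods. Infinite sets of periods with zero entropy are produced by cascades of nested periodic discs. Tresser conjectured that for area-contracting maps such a cascade must end in period doublings. Crovisier, Pujals and Tresser proved this under an additional hypothesis, mild dissipation.

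We prove it for every cascade of an area-contracting $C^{1+\alpha}$ diffeomorphism of a plane domain, and in particular for all dissipative H\'enon maps. The main step holds for any entropy: almost every fibre of the limit set of the cascade over its odometer is a single point. It follows that deep renormalizations are always mildly dissipative.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Per(f)$ denote the set of minimal periods of a map $f$. A basic problem of periodic point theory is to decide which sets of periods can occur when $f$ is smooth and its dynamics is simple. For finite sets the natural class is that of Morse--Smale diffeomorphisms. Write the Lefschetz numbers of iterations as $L(f^n)=\sum_{k\mid n}k\,a_k(f)$, and call $k$ an \emph{algebraic period} if $a_k(f)\neq0$. Graff, Marzantowicz, Michalak and Myszkowski \cite{GMMM} proved that every finite set is the set of algebraic periods of a Morse--Smale diffeomorphism of a surface (see also \cite{GMM}).

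This paper concerns the next case, in which the entropy is still zero but the set of periods is infinite. The standard mechanism behind it is the following.

\begin{definition}
Let $U\subset\RR^2$ be open and let $f\colon U\to\RR^2$ be a $C^{1+\alpha}$ embedding, $0<\alpha\le1$. We call $f$ \emph{area-contracting} if $|\det Df|<1$. A \emph{cascade} of $f$ consists of closed topological discs $D_1\supset D_2\supset\cdots$ and integers $P_1<P_2<\cdots$, each dividing the next, such that
\begin{itemize}
\item the discs $f^t(D_k)$, $0\le t<P_k$, are pairwise disjoint subsets of $U$;
\item $f^{P_k}(D_k)\subset\Int D_k$.
\end{itemize}
\end{definition}

A map with a cascade is also called infinitely renormalizable. For interval maps, a period which is not a power of $2$ forces positive entropy \cite{BF,Mi}. In the plane this is false. By rotating smaller and smaller periodic discs, one inside another, one obtains smooth cascades of zero entropy in which all the ratios $P_{k+1}/P_k$ are odd. Even an area-contracting map can have zero entropy and an orbit of period $3$ which turns around a sink. Tresser conjectured that contraction of area nevertheless restores the one-dimensional picture asymptotically: at the boundary of chaos, all but finitely many periods should belong to sequences of the form $m\cdot2^j$ (see \cite{GT} and the account in \cite{CPT}). For cascades, this is the following question.

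\begin{mainproblem}
Suppose that an area-contracting map of zero entropy has a cascade. Must $P_{k+1}/P_k$ be a power of $2$ for all large $k$?
\end{mainproblem}

Area-contracting cascades of doublings do exist \cite{GST,CLM}. The topological theory of Le Calvez and Tal \cite{LT} shows that odometers appear naturally for dissipative homeomorphisms without horseshoes, but it does not restrict their ratios.

The closest earlier result is due to Crovisier, Pujals and Tresser \cite{CPT}. They proved Tresser's conjecture for the \emph{mildly dissipative} embeddings of a disc, introduced in \cite{CP}. These are the area-contracting embeddings such that, for every ergodic measure not supported on a hyperbolic sink, the stable manifold of almost every point separates the disc. The hypothesis is a global condition on all stable manifolds, and it is what permits a reduction to one dimension. It holds for H\'enon maps with Jacobian of modulus less than $1/4$.

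We answer the Main Problem positively, without this hypothesis.

\begin{theorem}\label{thm:main1}
Let $(D_k,P_k)$ be a cascade of an area-contracting $C^{1+\alpha}$ embedding $f$. There is $k_1$ such that the following holds for every $k\ge k_1$. If $D_k$ contains a periodic point whose period is not of the form $2^jP_k$, then $f^{P_k}|_{D_k}$ has positive topological entropy.

In particular, if the entropy is zero, then $P_{k+1}/P_k$ is a power of $2$ for all $k\ge k_1$.
\end{theorem}

The proof rests on a structure theorem which needs no assumption on the entropy. Put
\[
X_k=\bigcap_{n\ge0}f^{nP_k}(D_k),\qquad X_k^t=f^t(X_k),\qquad \Xi_k=\bigcup_{t\in\ZZ/P_k}X_k^t,\qquad K=\bigcap_k\Xi_k .
\]
The sets $X_k^t$ are disjoint continua, permuted cyclically by $f$. Thus $f|_K$ factors onto the odometer $\Omega=\varprojlim\ZZ/P_k$ by a map $\pi$ whose fibres $\pi^{-1}(\omega)=\bigcap_kX_k^{\omega_k}$ are continua.

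\begin{theorem}\label{thm:main2}
For every cascade of an area-contracting $C^{1+\alpha}$ embedding, Haar-almost every fibre of $\pi$ is a single point. Consequently $f|_K$ is uniquely ergodic, and
\[
\lim_{k\to\infty}\frac1{P_k}\sum_{t\in\ZZ/P_k}\diam X_k^t=0 .
\]
\end{theorem}

The difficulty is that a fibre might run along a stable manifold instead of being cut by it. The limit set would then look like a comb with uncountably many teeth. Our main new idea is a descent which counts these teeth. By iterating backwards, we turn a family of teeth at mutual distances $e^{-h}$ into families at distances $e^{-\delta h}$, with $\delta$ as small as we wish, and we lose only a constant factor in their total number. Hence there are very few teeth. This forces extremely fast recurrence, which is then excluded by the argument of Shub and Sullivan \cite{SS}.

Once most of the continua $X_k^t$ are known to be small, we order periodic points by their stable manifolds, as in \cite{CPT}. Algebraic periods are used to replace sinks by orbits which have one-dimensional stable manifolds (Appendix~\ref{app}). Section~\ref{sec:final} contains applications, and says which part of Tresser's conjecture is not covered here.

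\section{Description of the dynamics near the limit set}

Fix a cascade, and $\lambda>0$ such that $|\det Df|\le e^{-\lambda}$ near $\Xi_1$. Note that $f(K)=K$ and that $K$ contains no periodic point.

\begin{lemma}\label{lem:exponent}
The upper Lyapunov exponent of every ergodic measure on $K$ is zero.
\end{lemma}

\begin{proof}
If it were negative, the measure would be supported on a sink \cite{Ka}. If it were positive, the measure would be hyperbolic. By Pesin theory there would be a set of positive measure such that, for any two of its points $x,y$, some point $w$ lies on the stable manifold of $x$ and on the unstable manifold of $y$.

The discs $f^t(D_k)$ form a neighbourhood of $K$. So $f^{-n}w$ and $f^{-n}y$ lie in the same disc for large $n$, and therefore $f^nw$ and $f^ny$ lie in the same disc for all $n\ge0$. Since $w$ is asymptotic to $x$, we get $\pi(x)=\pi(y)$. But every fibre has measure zero.
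\end{proof}

For a subadditive sequence of continuous functions, the growth rate of the maximum is the supremum of the growth rates over ergodic measures \cite{Sc}. Hence, for every $\varepsilon>0$ and all large $N$, the map $g=f^N$ and the number $b=e^{-\lambda N}$ satisfy
\begin{equation}\label{eq:basic}
\|Dg\|\le b^{-\varepsilon},\qquad |\det Dg|\le b\qquad\text{on a neighbourhood $V$ of $K$.}
\end{equation}
The next lemma is an estimate of Douady--Oesterl\'e type \cite{DO}.

\begin{lemma}\label{lem:dimension}
The upper box dimension of $K$ is at most $1$.
\end{lemma}

\begin{proof}
For small $r$, the image under $g$ of a ball of radius $r$ centred in $K$ lies in a rectangle with sides $4b^{-\varepsilon}r$ and $4b^{1/2}r$. Since $g(K)=K$, the covering numbers of $K$ satisfy $n(b^{1/2}r)\le Cb^{-\varepsilon-1/2}n(r)$, with an absolute constant $C$. Letting $N\to\infty$, we see that the dimension is at most $1+2\varepsilon$.
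\end{proof}

From now on we fix
\[
\kappa=10^{-3},\qquad\gamma=10^{-5}\alpha,\qquad\varepsilon=\gamma^4,
\]
and $g,b,V$ as in \eqref{eq:basic}, with $b\le1/100$. We also fix $k_0$ such that $\Xi=\Xi_{k_0}\subset V$. The letters $C,c$ denote positive constants which depend only on the choices already fixed.

By a \emph{segment} we mean a finite or infinite piece $(x_i)$ of a $g$-orbit in $\Xi$, together with non-zero vectors $v_i$ such that $v_{i+1}=Dg(x_i)v_i$. Its \emph{losses} $\ell_i\ge0$ are defined by $|v_{i+1}|=b^{\ell_i-\varepsilon}|v_i|$.

\begin{definition}
A time $i$ is \emph{forward $\beta$-regular} if $\ell_i+\dots+\ell_{i+m-1}\le\beta m$ for all $m$ allowed by the segment. It is \emph{$\beta$-regular} if, in addition, $\ell_{i-m}+\dots+\ell_{i-1}\le\beta m$ for all such $m$.
\end{definition}

By the maximal inequality, at most $\beta^{-1}\sum\ell_i$ times of a finite segment fail to be forward $\beta$-regular, and at most twice as many fail to be $\beta$-regular. For invariant measures we use the maximal ergodic theorem in the same way.

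At regular times there are stable curves of uniform size. Constructions of this kind go back to \cite{BC}; see also \cite{CP}. We prove the version that we need.

\begin{proposition}\label{prop:leaf}
There are constants $\rho,\theta>0$ and $0<r_1\le\rho/10$ with the following property. Let $(x_s,v_s)_{0\le s\le n}$, $n\le\infty$, be a segment for which $0$ is forward $\gamma$-regular. Say that $w$ \emph{follows $x_0$ up to time $m$} if $|g^sw-x_s|\le\rho b^{\kappa s}$ for $0\le s\le m$.

Then there is an arc $W\ni x_0$, called the \emph{leaf} of the segment. It is a graph over the interval $[-r_1,r_1]$ of the line $x_0+v_0^\perp$, and its chords make an angle at least $\theta$ with $v_0$. Moreover, for $s,m\le n$:
\begin{itemize}
\item[(a)] $|g^sw-g^sw'|\le Cb^{s/2}|w-w'|$ for $w,w'\in W$, and $\diam g^sW\le\frac{\rho}{10}b^{s/2}$;
\item[(b)] if $|w-x_0|\le r_1$ and $w$ follows $x_0$ up to time $m$, then $\dist(w,W)\le3\rho b^{(\kappa-\gamma)m}$;
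\item[(c)] $|g^sw-x_s|\le b^{-\varepsilon s}\dist(w,W)+\frac{\rho}{10}b^{s/2}$, provided that the first term on the right is at most $\rho$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $n<\infty$; the other case follows by taking a limit. Normalize $|v_0|=1$, so that $b^{\gamma s}\le|v_s|\le b^{-\varepsilon s}$. We take $\rho$ so small that the $5\rho$-neighbourhood of $\Xi$ lies in $V$.

Suppose that $|g^sw-x_s|\le5\rho b^{\kappa s}$ for $s<m$. Let $u$ be a unit vector making an angle at most $\theta$ with $v_0$, and put $u_s=Dg^s(w)u$. We claim that, if $\theta$ and $\rho$ are small, then
\begin{equation}\label{eq:cone}
|u_s-v_s|\le|v_s|/4\qquad(s\le m).
\end{equation}
The matrix $E_s=Dg(g^sw)-Dg(x_s)$ has norm at most $C\rho^\alpha b^{\kappa\alpha s}$. Hence
\[
|v_{s+1}\wedge u_{s+1}|\le b|v_s\wedge u_s|+C\rho^\alpha b^{(\kappa\alpha-2\varepsilon)s},
\]
and so $|v_s\wedge u_s|\le C(\theta+\rho^\alpha)b^{(\kappa\alpha-2\varepsilon)s}$. Write $u_s=c_sv_s+e_s$ with $e_s\perp v_s$. Then both $|e_s|/|v_s|$ and
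\[
|c_{s+1}-c_s|\le\bigl(|Dg(x_s)e_s|+|E_su_s|\bigr)/|v_{s+1}|
\]
are at most $C(\theta+\rho^\alpha)b^{(\kappa\alpha-4\gamma)s}$. Since $\kappa\alpha=100\gamma$, these bounds are summable, and \eqref{eq:cone} follows.

Let $\varphi(w)=\langle g^nw-x_n,v_n\rangle$. At a point $w$ which follows $x_0$ up to time $n$, \eqref{eq:cone} shows that $\varphi$ has positive derivative along all the vectors $u$ above. Let $t$ be a unit vector tangent to the level curve of $\varphi$ at $w$. Take $u=v_0$ and write $Dg^s(w)t=p_su_s+q_s$ with $q_s\perp u_s$. Comparing areas, we get $|q_s|\le2b^{(1-\gamma)s}$, and therefore $|p_{s+1}-p_s|\le Cb^{(1-2\gamma)s}$. The relation $Dg^n(w)t\perp v_n$ gives $|p_n|\le Cb^{(1-2\gamma)n}$. Thus $|p_s|\le Cb^{(1-2\gamma)s}$ and $|Dg^s(w)t|\le Cb^{s/2}$.

So the level curve through $x_0$ can be continued over an interval $[-r_1,r_1]$ of uniform size while its points keep following $x_0$. This defines $W$ and proves (a). Part (c) follows from (a) and \eqref{eq:basic}.

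For (b), let $\sigma$ be the line segment parallel to $v_0$ which joins $w$ to a point $w'\in W$. We show by induction that $g^s\sigma$ lies within $5\rho b^{\kappa s}$ of $x_s$ for $s\le m$. If this holds before time $s$, then \eqref{eq:cone} gives
\[
\tfrac34|v_s|\,|w-w'|\le|g^sw-g^sw'|\le2\rho b^{\kappa s}.
\]
It also shows that $g^s\sigma$ has length at most $\frac54|v_s||w-w'|\le\frac{10}3\rho b^{\kappa s}$, which completes the induction. The displayed inequality for $s=m$ gives (b).
\end{proof}

We also need a statement of Sard type, in the spirit of \cite{Yo}.

\begin{lemma}\label{lem:sard}
The set $Z_J=\{p\in K:\|Dg^J(g^{-J}p)\|<b^{\gamma^3J}\}$ has a cover whose sum of diameters tends to $0$ as $J\to\infty$.
\end{lemma}

\begin{proof}
Put $r=b^{2\gamma^3J/\alpha}$. For large $J$, Lemma~\ref{lem:dimension} gives a cover of $K$ by at most $r^{-1-\alpha/4}$ balls of radius $r$ centred in $K$. By \eqref{eq:basic}, the oscillation of $Dg^J$ on each of them is at most $CJb^{-2\varepsilon J}r^\alpha\le b^{\gamma^3J}$. If a ball meets $g^{-J}Z_J$, its image therefore has diameter at most $4rb^{\gamma^3J}$. The sum of these diameters is at most $4b^{\gamma^3J/2}$.
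\end{proof}

\section{Proof of main theorems}

\subsection{Combs and teeth}

Fix a number $0<r_*\le r_1$. In this subsection the constants may also depend on $r_*$.

\begin{definition}
A \emph{comb of scale $h$} is a finite family of triples $(y_i,W_i,Y_i)$ such that:
\begin{itemize}
\item $y_i\in K$ is the point at time $0$ of a segment which contains all the times in $[-1000h,1000h]$, and for which $0$ is $\gamma^2$-regular;
\item $W_i$ is the leaf of the forward part of this segment;
\item $Y_i\subset K$ is a continuum containing $y_i$, with $\diam Y_i\ge r_*$;
\item $W_i\cap Y_j=\emptyset$ and $\dist(W_i,W_j)\ge b^h$ for $i\neq j$.
\end{itemize}
\end{definition}

Choose $r_2>0$ and a rectangle $Q$ of height $4r_2$ and diameter less than $r_*$, with the following property. If the base point of a leaf is within $r_2$ of the centre of $Q$, and its vector $v_0$ makes an angle at most $\theta/2$ with the horizontal axis, then the leaf crosses $Q$ from bottom to top as a graph over the vertical axis and misses the vertical sides. These graphs are uniformly Lipschitz. We use all congruent copies of $Q$. Below, $l$ always denotes a power of $2$.

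\begin{definition}
A \emph{tooth of scale $l$} is a continuum $T\subset K$ with $\diam T\ge r_2$, such that $\diam g^{-j}T\ge r_*$ for all but at most $5l$ of the integers $j\in[20l,40l]$. Let $\nu(l)$ be the largest number of teeth of scale $l$ at mutual distances at least $b^{5l}$.
\end{definition}

The descent consists of the next two lemmas.

\begin{lemma}\label{lem:comb-teeth}
There is a constant $C_0$ such that every comb of scale $h$ has at most $C_0\bigl(1+\sum_{l\le h}\nu(l)\bigr)$ elements.
\end{lemma}

\begin{proof}
At the cost of a constant factor, we may assume that all the leaves cross one copy of $Q$ in the way just described. Number them $W_1,\dots,W_M$ from left to right. For $1<i<M$, let $s_i$ and $d_i$ be the largest and the smallest horizontal distance between $W_{i-1}$ and $W_{i+1}$ in $Q$. Then $d_i\ge b^h$.

\smallskip\noindent\emph{Step 1: $s_i\le Cd_i^{1/2}$.}
Let $m$ be the largest integer with $d_i\le\frac\rho2b^{(\kappa+\varepsilon)m}$, so that $m\le1000h$. Some point of $W_{i+1}$ is within $d_i$ of $W_{i-1}$. Apply Proposition~\ref{prop:leaf}(c) to this point and (a) to $W_{i+1}$. We find that every point of $W_{i+1}\cap Q$ follows $y_{i-1}$ up to time $m$. By (b), it is within $3\rho b^{(\kappa-\gamma)m}\le Cd_i^{1/2}$ of $W_{i-1}$. This proves the claim.

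\smallskip
Let $l_0$ be a large power of $2$, depending only on the constants. Since $\sum d_i\le C$, Step~1 shows that only boundedly many indices have $s_i>b^{l_0}$. We discard them. Every other index belongs to one of the classes
\[
I_l=\{i:b^{2l}<s_i\le b^l\},\qquad l_0\le l\le h .
\]
Let $T_i$ be the component of $Y_i\cap Q$ containing $y_i$. Since $Y_i\not\subset Q$, it reaches $\partial Q$. It lies between $W_{i-1}$ and $W_{i+1}$, so it reaches the top or the bottom. Thus $\diam T_i\ge r_2$, and every point of $T_i$ is within $s_i$ of $W_i$.

Keep every fourth index of $I_l$. Any two of the corresponding continua $T_i$ are separated in $Q$ by the strip between $W_{j-1}$ and $W_{j+1}$, for some $j\in I_l$. By Step~1 their distance is at least $cb^{4l}\ge b^{5l}$. So the lemma follows from the next step.

\smallskip\noindent\emph{Step 2: if $i\in I_l$, then $T_i$ is a tooth of scale $l$.}
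Consider the part of the segment of $y_i$ with times in $[-40l,360l]$. Its total loss is at most $400\gamma^2l$. Hence all but at most $400\gamma l\le5l$ of the times $-j$, $j\in[20l,40l]$, are forward $\gamma$-regular in this part. Fix such a $j$. Put $y'=g^{-j}y_i$ and $T'=g^{-j}T_i$, and let $W'$ be the leaf of the segment with times in $[-j,9j]$. Suppose that $\diam T'<r_*$.

If all of $T'$ were within $b^{2\kappa j}$ of $W'$, then (c) would give $\diam T_i<r_2$. Since $T'$ is connected and contains $y'$, there is therefore a point $w\in T'$ with
\[
\dist(w,W')=b^{2\kappa j}.
\]
We check that $w$ follows $y'$ up to time $10j$. For $s\le3j/2$, part (c) applied to $W'$ gives
\[
|g^sw-g^sy'|\le b^{2\kappa j-\varepsilon s}+\tfrac\rho{10}b^{s/2}\le\rho b^{\kappa s}.
\]
For $3j/2\le s\le10j$, we use that $g^jw\in T_i$ is within $b^l$ of $W_i$. Here $\kappa s\le0.4\,l$ and $(s-j)/2\ge s/6$. So part (c) applied to $W_i$ gives
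\[
|g^sw-g^sy'|\le b^{l-\varepsilon(s-j)}+\tfrac\rho{10}b^{(s-j)/2}\le\rho b^{\kappa s}.
\]
Now (b) yields $\dist(w,W')\le3\rho b^{10(\kappa-\gamma)j}<b^{2\kappa j}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:teeth-comb}
Let $0<\delta\le1/50$. For all sufficiently large $l$ there is a comb of scale $\delta l$ with at least $\nu(l)/2$ elements.
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_M$ be teeth of scale $l$ at mutual distances at least $b^{5l}$, with $M=\nu(l)\geq1$. Each of them contains at least $r_2b^{-5l}$ points at mutual distances at least $b^{5l}$. By Lemma~\ref{lem:dimension}, it follows that $M\le b^{-\delta l/4}$ for large $l$.

Put $J=60l$. Each $T_i$ projects onto an interval of length at least $r_2$ in some line. By Lemma~\ref{lem:sard}, the projection of $Z_J$ has measure less than $r_2/2$. So we can successively choose points $p_i\in T_i\setminus Z_J$ with
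\begin{equation}\label{eq:spread}
|p_i-p_{i'}|\ge\frac{r_2}{4M}\ge cb^{\delta l/4}\qquad(i\ne i').
\end{equation}
Equip the orbit from $g^{-J}p_i$ to $p_i$ with the images of a vector realizing the norm of $Dg^J$. This segment has total loss at most $2\gamma^3J$. Hence at most $4\gamma J\le l$ of its times are not $\gamma^2$-regular.

For each $i$, more than half of the integers $j\in[20l,40l]$ thus have two properties: the time $-j$ is $\gamma^2$-regular, and $\diam g^{-j}T_i\ge r_*$. Some $j$ has both properties for at least $M/2$ indices $i$. For these indices put $y_i=g^{-j}p_i$ and $Y_i=g^{-j}T_i$, and let $W_i$ be the leaf of the segment from $y_i$ to $p_i$. The segments extend at least $20l\ge1000\delta l$ steps in both directions from $y_i$. The arc $g^jW_i$ contains $p_i$ and has diameter less than $b^{5l}$. Hence $W_i\cap Y_{i'}=\emptyset$ for $i'\ne i$.

Finally, suppose that $w\in W_i$ and $w'\in W_{i'}$ satisfy $|w-w'|<b^{\delta l}$. By Proposition~\ref{prop:leaf}(a), the orbit of $w$ enters any prescribed neighbourhood of $K$ after a number of steps independent of $l$, and stays there up to time $j$. Apply \eqref{eq:basic} once more, with $\delta/100$ in place of $\varepsilon$, to a higher iterate of $f$. We obtain
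\[
|g^jw-g^jw'|\le C_\delta\,b^{\delta l-\delta j/100}\le C_\delta\,b^{\delta l/2},
\]
where $C_\delta$ does not depend on $l$. Therefore $|p_i-p_{i'}|\le C_\delta b^{\delta l/2}+\rho b^{10l}$. For large $l$ this contradicts \eqref{eq:spread}.
\end{proof}

\begin{proposition}\label{prop:count}
Every comb of scale $h\ge1$ has at most $Ch^{1/4}$ elements.
\end{proposition}

\begin{proof}
The constant $C_0$ does not depend on $\delta$. So we can choose $\delta\le1/50$ with $2C_0\delta^{1/4}/(1-2^{-1/4})\le1/2$. The two lemmas give
\[
\nu(l)\le2C_0\Bigl(1+\sum_{l'\le\delta l}\nu(l')\Bigr)
\]
for all $l$ beyond some $l_1$, where $l'$ runs over powers of $2$. Take $B\ge4C_0$ such that $\nu(l)\le B$ for $l\le l_1$. By induction, $\nu(l)\le Bl^{1/4}$ for all $l$. Now apply Lemma~\ref{lem:comb-teeth} again.
\end{proof}

\subsection{Fast recurrence and the size of the fibres}

The following lemma is a quantitative form of the argument of \cite{SS}.

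\begin{lemma}\label{lem:recurrence}
There is no point $x\in K$ such that, for every sufficiently large power of two $h$, some integer $1\le q\le h^{1/3}$ satisfies $|g^qx-x|\le b^{h/2}$.
\end{lemma}

\begin{proof}
Suppose that $x$ is such a point. Take a large $h_0$ and the corresponding $q_0$. Put $p=2q_0$, $B=Dg^{q_0}(x)$ and $A=Dg^p(x)$. Since $|\det B|\le b$, we have $\tr B^2\ge-2b$. The matrix $A-B^2$ is as small as we wish when $h_0$ is large, so $\tr A\ge-3b$. Together with $|\det A|\le b$, this shows that each eigenvalue of $A$ is either positive or of modulus at most $1/2$. Consequently the matrices
\[
S_q=I+A+\dots+A^{q-1}
\]
satisfy $|\det S_q|\ge1/9$, and so $\|S_q^{-1}\|\le9\|S_q\|$.

We prove by induction that $|g^px-x|\le b^{h/3}$ for all powers of two $h\ge h_0$. This is clear for $h=h_0$. Assume it for $h$, and take $q\le(2h)^{1/3}$ with $|g^qx-x|\le b^h$. Since $pq=O(h^{2/3})$, we have $|g^{pq}x-x|\le b^{h-O(h^{2/3})}$.

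Each of the vectors $g^{(i+1)p}x-g^{ip}x$, $0<i<q$, is obtained from the preceding one by an average of $Dg^p$ over points within $b^{h/3-O(h^{2/3})}$ of $x$. Summing these vectors, we get
\[
g^{pq}x-x=(S_q+E)(g^px-x),\qquad\|E\|\le b^{\alpha h/3-O(h^{2/3})}.
\]
As $\|S_q^{-1}\|\le b^{-O(h^{2/3})}$, it follows that $|g^px-x|\le b^{h-O(h^{2/3})}\le b^{2h/3}$. This completes the induction. Hence $x$ is periodic, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
The set of $\omega$ with a non-degenerate fibre is invariant, so it has Haar measure $0$ or $1$. Suppose that it has measure $1$, and let $\mu$ be an ergodic measure on $K$.

Equip almost every orbit with vectors in the Oseledets direction of exponent $0$ (Lemma~\ref{lem:exponent}). The mean loss is $\varepsilon$. So the set of points at which the whole orbit is $\gamma^2$-regular has measure at least $1-2\gamma^2$. Choose $r_*\le r_1$ so small that the set $\Lambda$ of such points whose fibre has diameter at least $r_*$ has positive measure. Each $z\in\Lambda$ has a leaf $W(z)$, with $n=\infty$. The points of $W(z)\cap K$ are asymptotic to $z$, so they lie in the fibre of $z$.

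Let $h$ be a large power of $2$. Points $z_1,\dots,z_M\in\Lambda$ in distinct fibres, whose leaves are at mutual distances at least $b^h$, form a comb with these leaves and fibres. Take a maximal such family. By Proposition~\ref{prop:count}, $M\le Ch^{1/4}$. Fibres have measure zero, so for almost every $z\in\Lambda$ the leaf $W(z)$ comes within $b^h$ of some $W(z_i)$. By Proposition~\ref{prop:leaf}(a) and (c), $\Lambda$ is then covered, up to a null set, by the sets
\[
\Lambda_i=\bigl\{z\in\Lambda:\ |g^nz-g^nz_i|\le\tfrac12b^{h/2}\ \text{ for all }n\in[4h,8h]\bigr\}.
\]

We now use the recurrence argument of \cite{Bo}. The points of $\Lambda_i$ which do not return to $\Lambda_i$ within $h^{1/3}$ steps form a set whose first $\lfloor h^{1/3}\rfloor$ images are disjoint. The union $N_h$ of these sets over $i$ therefore has measure at most $Ch^{-1/12}$. This is summable over the powers of $2$. So, for almost every $x$, the proportion of $n\in[4h,8h]$ with $g^{-n}x\in N_h$ tends to $0$. By the ergodic theorem, for $x$ in a set of positive measure, the proportion with $g^{-n}x\in\Lambda$ has a positive limit.

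Take a typical $x$ with both properties. For every large $h$ there are $n\in[4h,8h]$, $i$ and $1\le q\le h^{1/3}$ such that both $g^{-n}x$ and $g^{q-n}x$ lie in $\Lambda_i$. Then $|g^qx-x|\le b^{h/2}$, contrary to Lemma~\ref{lem:recurrence}.

Thus almost every fibre is a point. Every invariant measure on $K$ projects to Haar measure, so there is only one such measure. The last assertion follows by dominated convergence, because $\diam X_k^{\omega_k}$ decreases to $\diam\pi^{-1}(\omega)$.
\end{proof}

\subsection{Odd periods and entropy}

Leaves will give a linear order on most of the points of a periodic orbit, but not on all of them. We therefore need a form of the one-dimensional theory which tolerates missing points.

Let $p$ be an odd prime and let $R\subset\ZZ/p$ be linearly ordered. An \emph{interval} is a pair $\{x,y\}$ of distinct elements of $R$, regarded as the ends of an order interval. Its \emph{difference} is $\pm(x-y)$. An interval \emph{splits} into two intervals if it contains both of them and they have at most an end in common. A non-empty set $\mathcal G$ of differences is \emph{splitting} if, for each $d\in\mathcal G$, some interval of difference $d$ splits into two intervals with differences in $\mathcal G$.

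\begin{lemma}\label{lem:order}
If $|R|\ge0.99\,p$, then there is a splitting set.
\end{lemma}

\begin{proof}
Suppose not, and fix $d\neq0$. Consider the triples $x,x+d,x+2d$ in $R$. If the middle term lies between the other two, an interval of difference $2d$ splits into two of difference $d$. Otherwise an interval of difference $d$ splits into intervals of differences $d$ and $2d$. Since $\{d,2d\}$ is not splitting, only one of these cases occurs. So every progression $x_i=x+id$ contained in $R$ is either monotone or a zigzag of alternating peaks and valleys. If $p<100$, then $R=\ZZ/p$, and neither is possible around a cycle of odd length.

Let $p>100$, and consider progressions $x_0,\dots,x_{39}$ in $R$ with $d\neq0$. We claim that in a zigzag every valley lies below every peak (compare \cite{LMPY}). Otherwise take a peak below a valley, with indices as close as possible. After shifting and possibly reversing the indices, the valley is $x_0$ and the peak is $x_n$, with $n\ge3$ odd. By minimality,
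\[
x_2<x_n<x_0<x_1,\qquad x_{n-1}<x_n .
\]
Then $\{x_2,x_1\}$ splits into $\{x_2,x_n\}$ and $\{x_0,x_1\}$, while $\{x_{n-1},x_1\}$ splits into $\{x_{n-1},x_n\}$ and $\{x_0,x_1\}$. So $\{d,(n-2)d\}$ is splitting, and the claim follows.

Divide $R$ into a lower and an upper part, each of density at most $0.505$ in $\ZZ/p$. Consider four sets of twenty indices: the first half, the second half, the even indices and the odd indices. We have shown that for every progression in $R$ with $d\ne0$, the terms indexed by one of these sets all lie in one of the two parts.

Now choose $(x,d)\in(\ZZ/p)^2$ uniformly at random. The terms $x_0,\dots,x_{39}$ are uniform and pairwise independent. By Chebyshev's inequality, each of the eight events just described has probability at most $0.505/(20\cdot0.495)<0.052$. The probability that some term is outside $R$ is at most $0.4$, and the probability that $d=0$ is less than $0.01$. These events cover all cases, but their probabilities add up to less than $1$.
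\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $k\ge k_0$ be large, and suppose that $D_k$ contains a periodic point whose period is not of the form $2^jP_k$. By Proposition~\ref{prop:nonsink}, there is such a point which is not a hyperbolic sink. Let $O\subset\Xi_k$ be its $f$-orbit, let $mP_k$ be its period, and let $p$ be an odd prime dividing $m$. Put $F=f^{mP_k/p}$.

\smallskip\noindent\emph{Step 1: an ordered orbit.}
Equip $O$ with the eigendirections of the multiplier of modulus at least $1$. The mean loss on $O$ is at most $\varepsilon$. Call a point of $O$ \emph{good} if its whole forward $g$-orbit is a segment for which $0$ is forward $\gamma$-regular. The proportion of points which are not good is at most $\varepsilon/\gamma<1/400$. Each good point $z$ has a leaf $W(z)$, and distinct good points have disjoint leaves.

Leaves with nearby base points are almost parallel. Indeed, fix $s$ with $Cb^{s/2}<b^{\gamma s}/4$, where $C$ is the constant of Proposition~\ref{prop:leaf}(a). Let $z$ be good, with vector $v$. By uniform continuity of $Dg^s$, all chords in a ball of uniform size around $z$ which lie in a cone of uniform opening around $v$ are stretched under $g^s$ by a factor at least $b^{\gamma s}/2$. So they are not chords of any leaf with $n=\infty$. Consequently there is $r_3>0$, independent of $k$, and a rectangle $Q'$ containing the $r_3$-ball around $z$, such that the leaves of all good points in this ball cross $Q'$ from bottom to top as graphs.

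The set $O$ is a union of $F$-orbits of $p$ points, and each of them lies in a single continuum $X_k^t$. In at least three quarters of these orbits, at least $99\%$ of the points are good. By Theorem~\ref{thm:main2}, if $k$ is large, then more than half of the continua $X_k^t$ have diameter less than $r_3$. So we can choose an $F$-orbit with both properties, contained in $X=X_k^t$. Identify it with $\ZZ/p$, so that $F$ adds $1$. Its set $R$ of good points is linearly ordered by the leaves in a rectangle $Q'\supset X$.

If $z$ and $F^jz$ are good and $j\ge1$, then
\begin{equation}\label{eq:invariance}
F^j(W(z))\subset W(F^jz).
\end{equation}
Indeed, $F^j=f^n$ with $n\ge P_k$. For large $k$, part (a) of Proposition~\ref{prop:leaf} shows that the points of $F^j(W(z))$ are within $r_1$ of $F^jz$ and follow it forever. So (b) applies.

\smallskip\noindent\emph{Step 2: entropy.}
For an interval $I$, let $\Sigma(I)$ be the closed strip in $Q'$ between the leaves of its ends. Say that a continuum $Y\subset X$ \emph{crosses} $I$ if it meets both of these leaves. We use two facts.
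\begin{itemize}
\item If $Y$ crosses $I$ and $I$ contains $I'$, then some subcontinuum of $Y\cap\Sigma(I')$ crosses $I'$.
\item If $Y$ crosses $I$ and $I'$ has the same difference as $I$, then $F^jY$ crosses $I'$ for some $1\le j\le p$.
\end{itemize}
The first is a standard property of continua. The second follows from \eqref{eq:invariance} and $F(X)=X$.

Let $\mathcal G$ be a splitting set given by Lemma~\ref{lem:order}, and let $Y$ cross an interval with difference in $\mathcal G$. After at most $p$ iterations, its image contains continua $Y_1\subset\Sigma(I_1)$ and $Y_2\subset\Sigma(I_2)$. They cross intervals $I_1,I_2$ which have differences in $\mathcal G$ and at most one common end $z$.

If there is such an end, we shrink $Y_1$ as follows. For some $j\le p$, the continuum $F^jY_1$ crosses an interval which has the end $F^jz$ and splits into two intervals with differences in $\mathcal G$. One of these, say $I'$, does not have $F^jz$ as an end. Replace $Y_1$ by a subcontinuum whose image under $F^j$ lies in $\Sigma(I')$ and crosses $I'$. By \eqref{eq:invariance}, the compact set $X\cap\Sigma(I_1)\cap F^{-j}\Sigma(I')$ misses $W(z)$, and hence misses $\Sigma(I_2)$.

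Only finitely many such configurations occur. So there is $\eta>0$, independent of $Y$, such that $Y$ contains two subcontinua with the following property. Their images are at distance at least $\eta$ at some time $j\le p$, and each of them again crosses an interval with difference in $\mathcal G$ at a time between $j$ and $2p$. Starting from $Y=X$ and repeating this $n$ times, we obtain $2^n$ points of $X$ which are $(2pn+1,\eta)$-separated. Hence $F|_X$ has entropy at least $(\log2)/(2p)$, and $f^{P_k}|_{D_k}$ has positive entropy.

\smallskip
For the last assertion, Brouwer's theorem gives a point of period exactly $P_{k+1}$ in $D_{k+1}\subset D_k$.
\end{proof}

\section{Final discussion and applications}\label{sec:final}

The hypothesis of \cite{CP,CPT} turns out to hold automatically at deep levels of a cascade.

\begin{corollary}\label{cor:mild}
For every cascade of an area-contracting $C^{1+\alpha}$ embedding and all large $k$, the map $G=f^{P_k}\colon D_k\to D_k$ is mildly dissipative.
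\end{corollary}

\begin{proof}
Consider an ergodic measure of $G$ which is not supported on a hyperbolic sink. Its upper exponent is non-negative. For the $f$-invariant measure which it generates on $\Xi_k$, the mean loss in the upper Oseledets direction is at most $\varepsilon$. So the forward $\gamma$-regular points have measure at least $1-\gamma^3$.

By Theorem~\ref{thm:main2}, if $k$ is large, a set of such points of positive measure lies in continua $X_k^t$ of diameter less than $r_1$. Their leaves have points outside $X_k^t$ on both sides. By ergodicity, for almost every $x\in X_k$, neither branch of the stable manifold of $x$ is contained in $X_k$.

The number of stable branches of $x$ which stay in $\Int D_k$ does not decrease along orbits, so it is constant almost everywhere. Such a branch is therefore the image of another one under every iterate of $G$, and so lies in $X_k$. Hence both branches reach $\partial D_k$.
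\end{proof}

Recall from \cite{CPT} that the set of periods of a mildly dissipative embedding of a disc with zero entropy is the union of a finite set and of finitely many sets $\{m_i2^j:j\ge0\}$. This applies to $G$, after replacing $D_k$ by a slightly smaller smooth disc. Together with Theorem~\ref{thm:main1}, it gives the following.

\begin{corollary}
If a cascade of an area-contracting $C^{1+\alpha}$ embedding has zero entropy, then for large $k$ the set $\Per(f^{P_k}|_{D_k})$ consists of powers of $2$ and contains all but finitely many of them.
\end{corollary}

\begin{corollary}
Let $H(x,y)=(1-ax^2+y,\,cx)$ be a H\'enon map with $0<|c|<1$. The limit set of every cascade of $H$ is uniquely ergodic. If $H$ has zero entropy on its set of bounded orbits, then in every cascade all but finitely many of the ratios $P_{k+1}/P_k$ are powers of $2$.
\end{corollary}

\begin{remark}
Tresser's conjecture has a second, global part. It requires one to show that periodic orbits of unbounded periods in a map of zero entropy are always organized in cascades, and to describe the boundary of the set of maps with zero entropy. For mildly dissipative maps this is done in \cite{CPT}. We do not prove it for general area-contracting maps, since our results assume that a cascade is given. We also obtain no bound for $k_1$.
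\end{remark}

\appendix
\section{Algebraic periods and non-attracting orbits}\label{app}

A self-map of a disc has no algebraic period other than $1$. So the contribution of a sink of higher period must be cancelled by other orbits. The following proposition makes this precise, using the idea of virtual periods from \cite{CMY}.

\begin{proposition}\label{prop:nonsink}
Let $G$ be an area-contracting $C^1$ embedding of a neighbourhood of a closed disc $D$, with $G(D)\subset\Int D$. If $G$ has a periodic point in $D$ whose period is not a power of $2$, then it has such a point which is not a hyperbolic sink.
\end{proposition}

\begin{proof}
Let $G_n\to G$ in the $C^1$ topology. Suppose that points $x_n\in D$ of minimal period $m$ for $G_n$ converge to a point $x$ of minimal period $d$ for $G$. We claim that $m\in\{d,2d\}$.

Put $e=2d$ if $2d\mid m$, and $e=d$ otherwise. Let $A=DG^e(x)$. Since $G$ contracts area, the only possible eigenvalues of $DG^d(x)$ on the unit circle are $\pm1$. By the choice of $e$, the matrix $S=I+A+\dots+A^{m/e-1}$ is invertible. As in \cite{SS},
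\[
0=G_n^mx_n-x_n=(S+o(1))(G_n^ex_n-x_n).
\]
Hence $m=e$, which proves the claim.

Now suppose that all the periodic points of $G$ in $D$ whose period is not a power of $2$ are hyperbolic sinks. Let $m$ be the period of one of them. By the Kupka--Smale theorem, we can choose the maps $G_n$ so that all their periodic points in $D$ are hyperbolic. By the claim, for large $n$ every point of period $m$ or $m/2$ of $G_n$ is a sink. At least one sink of period $m$ persists.

For such a map, $a_m(G_n)$ is the sum of the indices of the orbits of period $m$, minus the sum of the indices of those orbits of period $m/2$ which have an odd number of multipliers less than $-1$ (see \cite{Do,JM}). Thus $a_m(G_n)$ is the number of attracting orbits of period $m$, which is positive. But all the Lefschetz numbers of a self-map of a disc equal $1$, so $a_m(G_n)=0$.
\end{proof}

\begin{thebibliography}{99}

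\bibitem{BC} M. Benedicks, L. Carleson, \emph{The dynamics of the H\'enon map}, Ann. of Math. 133 (1991), 73--169.

\bibitem{Bo} M. Boshernitzan, \emph{Quantitative recurrence results}, Invent. Math. 113 (1993), 617--631.

\bibitem{BF} R. Bowen, J. Franks, \emph{The periodic points of maps of the disk and the interval}, Topology 15 (1976), 337--342.

\bibitem{CLM} A. de Carvalho, M. Lyubich, M. Martens, \emph{Renormalization in the H\'enon family, I: universality but non-rigidity}, J. Stat. Phys. 121 (2005), 611--669.

\bibitem{CMY} S.-N. Chow, J. Mallet-Paret, J. A. Yorke, \emph{A periodic orbit index which is a bifurcation invariant}, Lecture Notes in Math. 1007, Springer, 1983, 109--131.

\bibitem{CP} S. Crovisier, E. Pujals, \emph{Strongly dissipative surface diffeomorphisms}, Comment. Math. Helv. 93 (2018), 377--400.

\bibitem{CPT} S. Crovisier, E. Pujals, C. Tresser, \emph{Mildly dissipative diffeomorphisms of the disk with zero entropy}, Acta Math. 232 (2024), 221--323.

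\bibitem{Do} A. Dold, \emph{Fixed point indices of iterated maps}, Invent. Math. 74 (1983), 419--435.

\bibitem{DO} A. Douady, J. Oesterl\'e, \emph{Dimension de Hausdorff des attracteurs}, C. R. Acad. Sci. Paris 290 (1980), 1135--1138.

\bibitem{GST} J.-M. Gambaudo, S. van Strien, C. Tresser, \emph{H\'enon-like maps with strange attractors: there exist $C^\infty$ Kupka--Smale diffeomorphisms on $S^2$ with neither sinks nor sources}, Nonlinearity 2 (1989), 287--304.

\bibitem{GT} J.-M. Gambaudo, C. Tresser, \emph{How horseshoes are created}, in: Instabilities and Nonequilibrium Structures III, Kluwer, 1991.

\bibitem{GMM} G. Graff, W. Marzantowicz, \L. P. Michalak, \emph{Dold coefficients of quasi-unipotent homeomorphisms of orientable surfaces}, arXiv:2411.19313.

\bibitem{GMMM} G. Graff, W. Marzantowicz, \L. P. Michalak, A. Myszkowski, \emph{Every finite set of natural numbers is realizable as algebraic periods of a Morse--Smale diffeomorphism}, arXiv:2408.12372.

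\bibitem{JM} J. Jezierski, W. Marzantowicz, \emph{Homotopy Methods in Topological Fixed and Periodic Points Theory}, Springer, 2006.

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{LT} P. Le Calvez, F. Tal, \emph{Topological horseshoes for surface homeomorphisms}, Duke Math. J. 171 (2022), 2519--2626.

\bibitem{LMPY} T.-Y. Li, M. Misiurewicz, G. Pianigiani, J. A. Yorke, \emph{No division implies chaos}, Trans. Amer. Math. Soc. 273 (1982), 191--199.

\bibitem{Mi} M. Misiurewicz, \emph{Horseshoes for mappings of the interval}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. 27 (1979), 167--169.

\bibitem{Sc} S. J. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998), 334--350.

\bibitem{SS} M. Shub, D. Sullivan, \emph{A remark on the Lefschetz fixed point formula for differentiable maps}, Topology 13 (1974), 189--191.

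\bibitem{Yo} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\end{thebibliography}

\end{document}
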